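# Conical corrections to the theta function formula for the Ising model on higher genus lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $4^g$ Pfaffians that make up the critical Ising partition function on lattices of genus $g\ge2$ with conical singularities. Costa-Santos and McCoy found numerically that their ratios tend to ratios of theta constants. We prove an expansion of the squared Pfaffians which contains this limit and every correction of order lower than the square of the mesh. The corrections are fractional powers of the mesh. Their coefficients are products of Gamma functions and minors of the Szegő kernel at the singularities, and they are the same for all isoradial lattices. On the genus two triangular lattices of size $L$, the six odd Pfaffians are positive and of exact relative order $L^{-1/2}$, and the even ratios converge at the sharp rate $L^{-1}$. Both constants are given in closed form.

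## I. INTRODUCTION

On a lattice of genus $g$ the Ising partition function is a signed sum of $4^g$ Pfaffians $P_k$, one for each spin structure $k$. Costa-Santos and McCoy [1,2] evaluated these Pfaffians numerically on critical square and triangular lattices of genus two. They found that, for a large lattice,

$$
\frac{P_k}{P_l}\longrightarrow\left|\frac{\Theta[k](0|\Omega)}{\Theta[l](0|\Omega)}\right|, \tag{1.1}
$$

where $\Omega$ is the period matrix of the limiting surface. This agrees with conformal field theory [3] and with the exact results on the torus [4,5].

Equation (1.1) gives no rate. For the odd spin structures it says only that the ratio vanishes. In this paper we prove (1.1) in every genus and determine its corrections. For the triangular lattices of [1], with linear size $L$ and horizontal coupling $K_h$, the result is

$$
P_k=N_L\,|\Theta[k](0|\Omega)|\left(1+\kappa^2|S_k(p_1,p_2)|^2+O(L^{-2})\right)\qquad(k\text{ even}),\tag{1.2}
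$$

$$
P_k=N_L\left(\kappa\,|h_k(p_1)|^2+\kappa\,|h_k(p_2)|^2+O(L^{-3/2})\right)\qquad(k\text{ odd}),\tag{1.3}
$$

$$
\kappa=\frac{\Gamma(3/4)}{2\,\Gamma(1/4)}\sqrt{\frac{\cosh 2K_h}{L}} .
$$

Here $N_L$ does not depend on $k$, the points $p_1,p_2$ are the conical singularities, $S_k$ is the Szegő kernel and $h_k$ is the holomorphic spinor. Theorem 2 gives the general formula, for any genus, any cone angles in $2\pi\mathbb N$, and isoradial lattices that need not be periodic.

The closest rigorous work concerns dimers. Dubédat [6] studied the variation of Kasteleyn determinants along families of flat connections on the torus. Basok [7] extended this method and proved the dimer analogue of (1.1) for generic surfaces. For the Ising model, Cimasoni [8] developed the algebra of critical Kac–Ward determinants on flat surfaces. We know of no published proof of (1.1) for the Ising model with $g\ge2$, and of no evaluation of its corrections.

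On the heuristic side, Cardy and Calabrese [9] predicted fractional corrections from relevant operators located at conical points. The Gamma ratio in $\kappa$ occurs in the calculation by Calabrese and Essler [10] of Rényi entropies for one interval of the XX chain.

We follow the variational strategy of [6,7]. The additional step is to approximate the lattice Green function to second order, by matching the Szegő kernel with exact solutions on the lattice cone.

The paper is organized as follows. Section II defines the lattices and rewrites the Pfaffians in terms of an orthogonal matrix. Section III states the results. Section IV constructs lattice holomorphic spinors and proves an a priori bound. Section V evaluates the determinants. Section VI treats genus two, and Section VII contains our conclusions.

## II. THE KASTELEYN AND KAC–WARD FORMALISM

### A. The lattices

Let $\Sigma$ be a compact Riemann surface of genus $g\geq2$. Let $\omega$ be a holomorphic differential with zeros $p_j$ of orders $n_j-1$, and put $n=\max n_j$. The coordinate $z=\int\omega$ makes $\Sigma$ flat, with cone angle $2\pi n_j$ at $p_j$. Near $p_j$ we centre $z$ and define a local coordinate $\zeta_j$ by $z=\zeta_j^{n_j}$.

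We consider tilings $\Lambda$ of $\Sigma$ by rhombi of side $\delta\to0$ with three properties.

1. The vertices are coloured alternately black and white, and each $p_j$ is a white vertex.
2. All rhombus angles lie in $[\theta_*,\pi-\theta_*]$, for a fixed $\theta_*>0$.
3. There is a fixed finite cover of $\Sigma$ by open discs, each free of zeros or centred at a $p_j$. On each disc, $\Lambda$ is the pull-back by $z$ of a rhombic tiling of the plane with property 2.

The Ising lattice $G$ consists of the black vertices and the diagonals joining them. If the rhombus of an edge $e$ has angle $2\theta_e$ at its black vertices, the critical coupling is

$$
t_e=\tanh K_e=\tan(\theta_e/2),\qquad\text{that is,}\qquad \sinh 2K_e=\tan\theta_e. \tag{2.1}
$$

Constants in $O(\cdot)$ depend only on $(\Sigma,\omega)$, $\theta_*$ and the cover.

The lattices of [1] belong to this class. They are covers of a toroidal triangular lattice, branched over a triangular face. For positive couplings, the criticality condition $\sum_{i<j}\sinh2K_i\sinh2K_j=1$ says that $\theta_h+\theta_v+\theta_d=\pi/2$. Draw each triangle with angles $\pi/2-\theta_i$, and take the circumcentres as white vertices. If horizontal edges have length $1/L$, then $\Sigma$ does not depend on $L$ and

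$$
\delta=\frac{\cosh 2K_h}{2L}.\tag{2.2}
$$

The two hexagonal faces become cones with $n_1=n_2=2$. The square lattices of [2] are included in the same way.

### B. The Pfaffians

We label spin structures by half-integer characteristics $k$. Dividing the sections of $k$ by $(dz)^{1/2}$ gives a flat line bundle $\mathcal L_k$ on $\Sigma\setminus\{p_j\}$. Its monodromies are $\pm1$, and the monodromy around $p_j$ is $(-1)^{n_j-1}$. Local formulas below are written in flat trivializations.

The Kac–Ward matrix $W_k$ acts on $\mathcal L_k$-valued functions on the oriented edges of $G$. Its entry $(e,e')$ is $t_e\exp(\frac i2\angle(e,e'))$ if $e'$ follows $e$ without backtracking, and zero otherwise. By [11, Theorem 2.1], $\det(1-W_k)=P_k^2$, where $P_k$ is a polynomial in the $t_e$ with constant term one, and

$$
Z=2^{|V(G)|-g}\prod_e\cosh K_e\;\Big(\sum_{k\text{ even}}P_k-\sum_{k\text{ odd}}P_k\Big).\tag{2.3}
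$$

We have used that the Arf invariant of $k$ is its parity [12]. Up to sign and labelling, the $P_k$ are the Kasteleyn Pfaffians used in [1]; see [11,13].

### C. An orthogonal matrix on the corners

A *corner* $c$ is an edge of $\Lambda$. We also write $c$ for its midpoint. Let $d_c$ be the vector from its black end to its white end, and choose $\eta_c=(d_c/\delta)^{1/2}$. A *spinor* $X$ assigns to each corner a value in the flat bundle, and this value changes sign with $\eta_c$.

Take a rhombus $q$ with vertices $u_0,w_0,u_1,w_1$ in counterclockwise order, the $u_i$ being black. Label its sides $c_1=u_0w_0$, $c_2=u_1w_0$, $c_3=u_1w_1$, $c_4=u_0w_1$. Choose $\eta_3=i\eta_1$, $\eta_4=e^{i\theta}\eta_1$ and $\eta_2=i\eta_4$, and define

$$
(UX)_1=\cos\theta\,X_4-\sin\theta\,X_2,\qquad (UX)_3=\sin\theta\,X_4+\cos\theta\,X_2. \tag{2.4}
$$

Every corner is of type $c_1$ or $c_3$ in exactly one rhombus, the one to the left of $d_c$. So (2.4) defines a matrix $U$, and $U=U_k$ is real orthogonal for the bundle $\mathcal L_k$. The equation $X=UX$ is the Ising propagation equation [14,15]. If it holds at $c_1$ and $c_3$, we say that $X$ is a *solution* at $q$.

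Along an oriented lattice path, put $s_c=1$ for a step from black to white and $s_c=-1$ otherwise. With $Y=(1-U)X$ we have

$$
\sum_{c\in\partial q}s_c\eta_cX(c)=\eta_1(Y_1+iY_3),\qquad \sum_{c\in\partial q}s_c\bar\eta_cX(c)=\bar\eta_1(Y_1-iY_3).\tag{2.5}
$$

**Lemma 1.** *For every $k$ we have $P_k\ge0$ and $\det(1-U_k)=C_GP_k^2$, where $C_G>0$ does not depend on $k$.*

The first statement follows from a norm bound of Lis [16], and the second is a form of an identity of Cimasoni [17]. We include the proofs.

*Proof.* Let $e_1,\dots,e_r$ leave a black vertex in directions $\alpha_1<\dots<\alpha_r<\alpha_1+2\pi$. Write $\bar e$ for the reversed edge. Then

$$
(WF)(\bar e_l)=-it_l\sum_j\operatorname{sgn}(j-l)\,e^{i(\alpha_j-\alpha_l)/2}F(e_j).\tag{2.6}
$$

Thus $W$ is conjugate to a unitary matrix times a block diagonal matrix, with Hermitian blocks $-i\operatorname{sgn}(j-l)\sqrt{t_lt_j}$. Such a block has symmetric spectrum and characteristic polynomial $\operatorname{Re}\prod_j(\xi+it_j)$. This polynomial has no root $\xi>1$, because $\sum_j\arctan t_j=\pi/2$.

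Hence the spectral radius of $W$ is at most one. It follows that $P_k$ does not vanish when all weights are multiplied by a number in $[0,1)$. Therefore $P_k\geq0$.

Now let $X_j$ be the value of a spinor at the corner between $e_j$ and $e_{j+1}$, with $\arg\eta$ between $\alpha_j/2$ and $\alpha_{j+1}/2$. Put $X_0=-X_r$, and define $(AX)(e_j)=e^{-i\alpha_j/2}(X_j-X_{j-1})$. The sum (2.6) telescopes to

$$
(WAX)(\bar e_l)=it_le^{-i\alpha_l/2}(X_l+X_{l-1}).
$$

Return to the labelling of (2.4), and let $e=u_0u_1$ have direction $\alpha=2\arg\eta_1+\theta$. Using $\cos\theta+t\sin\theta=1$ and $\sin\theta-t\cos\theta=t$, we get

$$
((1-W)AX)(e)=-e^{-i\alpha/2}(Y_1+tY_3),\qquad ((1-W)AX)(\bar e)=ie^{-i\alpha/2}(Y_3-tY_1).
$$

Each vertex block of $A$ has determinant of modulus 2. Hence $2^{|V(G)|}P_k^2=\prod_e(1+t_e^2)\,|\det(1-U_k)|$. Finally, $\det(1-U_k)\geq0$ because $U_k$ is real orthogonal. ∎

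## III. RATIOS OF DETERMINANTS AND THETA FUNCTIONS

Fix a canonical homology basis $A_l,B_l$ of curves avoiding the $p_j$. Let $v=(v_l)$ be the normalized holomorphic differentials and $\Omega$ the period matrix. For $\chi=(a,b)\in\mathbb C^{2g}$ put

$$
\Theta[\chi](\mathbf z)=\sum_{\mathbf n\in\mathbb Z^g}e^{i\pi(\mathbf n+a)^T\Omega(\mathbf n+a)+2\pi i(\mathbf n+a)^T(\mathbf z+b)},\qquad \Theta_\chi=\Theta[\chi](0).
$$

Let $E(x,y)\sim x-y$ be the prime form. When $\Theta_\chi\ne0$, the Szegő kernel is

$$
S_\chi(x,y)=\frac{\Theta[\chi](\int_y^xv)}{\Theta_\chi\,E(x,y)}.\tag{3.1}
$$

For odd $k$ put $h_k^2=\sum_l\partial_l\Theta[k](0)\,v_l$. Then $\Theta[k](\int_y^xv)=E(x,y)h_k(x)h_k(y)$. For even $k$ with $\Theta_k=0$, the function $\Theta[k](\int_y^xv)$ vanishes identically. See [18] for these facts. Half-differentials at $p_j$ are always evaluated in the coordinate $\zeta_j$.

Let $\mathcal I$ be the set of pairs $(j,m)$ with $0\le m<n_j$. Define a matrix $\mathbf S$ indexed by $\mathcal I$. Its entry $((i,l),(j,m))$ is the coefficient of $\zeta_i(x)^l\zeta_j(y)^m$ in

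$$
S_\chi(x,y)-\frac{\mathbf 1_{i=j}}{\zeta_j(x)-\zeta_j(y)} .
$$

For $I,J\subset\mathcal I$ of equal size, put

$$
D_{IJ}(\chi)=\Theta_\chi\det\mathbf S_{IJ},\qquad D_{\emptyset\emptyset}=\Theta_\chi.\tag{3.2}
$$

These are entire functions of $\chi$. Indeed, Fay's identity [18, Corollary 2.19] expresses $\Theta_\chi\det[S_\chi(x_i,y_j)]$ as $\Theta[\chi](\sum_i\int_{y_i}^{x_i}v)$ times a factor independent of $\chi$. After the poles are subtracted, a minor is a linear combination of such determinants, with coefficients independent of $\chi$. Cauchy's formula then extracts $D_{IJ}$.

The lattice enters only through the amplitudes

$$
\mu(\nu)=-\Big(\frac\delta2\Big)^{2\nu}\frac{\Gamma(\frac12+\nu)}{\Gamma(\frac12-\nu)},\qquad \mu_{jm}=\mu\Big(\frac{2m+1}{2n_j}\Big),\qquad \mu_I=\prod_{(j,m)\in I}\mu_{jm}.\tag{3.3}
$$

**Theorem 2.** *For small $\delta$ there is $N_\delta>0$ such that all $4^g$ spin structures satisfy*

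$$
P_k=N_\delta\Big(\sum_{|I|=|J|}\mu_I\mu_J\,|D_{IJ}(k)|^2+O(\delta^2)\Big)^{1/2}.\tag{3.4}
$$

The term $I=J=\emptyset$ gives (1.1). To display the next terms, put

$$
\kappa_j=-\mu_{j0}=\Big(\frac\delta2\Big)^{1/n_j}\frac{\Gamma(\frac12+\frac1{2n_j})}{\Gamma(\frac12-\frac1{2n_j})}>0 .
$$

**Corollary 3.**

*(i) If $k$ is even and $\Theta_k\neq0$, then*

$$
\begin{aligned}
\frac{P_k}{N_\delta|\Theta_k|}&=\sum_{|J|\text{ even}}\mu_J\,|\mathrm{Pf}\,\mathbf S_{JJ}|^2+O(\delta^2)\\
&=1+\sum_{i<j}\kappa_i\kappa_j|S_k(p_i,p_j)|^2+O(\delta^{4/n}).
\end{aligned}
$$

*If $k$ is even and $\Theta_k=0$, then $P_k/N_\delta=O(\delta^{2/n})$.*

*(ii) If $k$ is odd, then*

$$
P_k/N_\delta=\sum_j\kappa_j|h_k(p_j)|^2+O(\delta^{2/n}).
$$

*The error is $O(\delta^{3/n})$ if $h_k(p_j)\ne0$ for some $j$ with $n_j=n$.*

*(iii) The signed sum in (2.3) equals*

$$
N_\delta\Big(\sum_{k\text{ even}}|\Theta_k|-\sum_j\kappa_j\sum_{k\text{ odd}}|h_k(p_j)|^2+O(\delta^{2/n})\Big).
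$$

*On every surface, the second term is negative and of exact order $\delta^{1/n}$.*

## IV. HOLOMORPHIC SPINORS ON THE LATTICE

### A. Sampling continuum spinors

Write $\langle f\rangle_c$ for the mean of $f$ over the two ends of $c$, and set

$$
[f,\tilde f](c)=\eta_c\langle f\rangle_c+\bar\eta_c\langle\tilde f\rangle_c .
$$

Along any closed lattice path the signs $s_c$ alternate, so

$$
\sum s_c\langle f\rangle_c=0\quad\text{for every function } f.\tag{4.1}
$$

For $X=[f,\tilde f]$, the sums (2.5) are therefore $\delta^{-1}$ times the trapezoid approximations to $\oint f\,dz$ and $\oint\tilde f\,d\bar z$. The leading errors on opposite sides of a rhombus cancel. If $f$ is holomorphic and $\tilde f$ is antiholomorphic near $q$, this gives

$$
(1-U)[f,\tilde f]=O\big(\delta^3\sup\nolimits_q(|f'''|+|\tilde f'''|)\big).\tag{4.2}
$$

### B. Discrete exponentials

In Sections IV B and IV C, $\Lambda$ is a tiling of the plane. A *track* is a maximal chain of rhombi glued along parallel sides. Shortest lattice paths cross each track that separates their ends once, and cross no other track [19]. Their steps lie in a sector of opening less than $\pi$ [20, Proposition 3].

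The opening is in fact at most $\pi-\theta_*$. Suppose that two steps $d,d'$ make a larger angle. Their tracks cannot cross, so the sides containing the end of the path are nested, say with that of $d'$ inside that of $d$. Each track is a Lipschitz line whose segments make an angle at least $\theta_*$ with its transverse direction. The ray from the end of the path in direction $d'$ therefore never crosses the track of $d'$. It must cross the track of $d$, since $d'$ is within $\theta_*$ of $-d$. This is a contradiction.

Fix a base vertex. For a path with steps $d_j$ from it to $u$, define as in [21]

$$
\exp_\lambda(u)=\prod_j\frac{1+\lambda d_j/2}{1-\lambda d_j/2},\qquad \psi_\lambda(c)=\eta_c\langle\exp_\lambda\rangle_c .
$$

The increment of $\exp_\lambda$ along $d_c$ is $\lambda d_c\langle\exp_\lambda\rangle_c$. By (2.5) and (4.1), $\psi_\lambda$ is a solution. If the base vertex is white, substitution gives

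$$
\psi_\lambda(c)=\frac{\lambda'\delta}{2}\,\overline{\psi_{\overline{\lambda'}}(c)},\qquad \lambda'=\frac4{\delta^2\lambda}.\tag{4.3}
$$

We need one estimate. Let $F(\lambda)$ be a product as in $\exp_\lambda$, multiplied by one or two factors $(1-\lambda d'/2)^{-1}$ with $|d'|=\delta$. Put $\xi=\sum d_j+\frac12\sum d'$, and assume that $|\xi|/\delta$ is large. Suppose that on some ray $\operatorname{Re}(\lambda d_j)\le-c_0|\lambda|\delta$ and $\operatorname{Re}(\lambda d')\le0$. Then

$$
|F(\lambda)-e^{\lambda\xi}|\le C\delta^2\big(|\lambda|^2+|\xi||\lambda|^3\big)e^{-c_1|\lambda\xi|}\tag{4.4}
$$

on the part $|\lambda|\le2/\delta$ of the ray, and also for all $|\lambda|\le1/|\xi|$.

To see this, expand $\log F$ when $\delta^2|\xi||\lambda|^3\le1$. On the rest of the ray, each factor of $\exp_\lambda$ has modulus at most $e^{-c|\lambda|\delta}$. Both terms on the left are then $O(e^{-c_1|\lambda\xi|})$.

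### C. The plane and the cone

The next two lemmas adapt contour integrals of Kenyon [21] and Dubédat [6].

**Lemma 4.** *There is a kernel $\mathcal G_0$ with $(1-U)\mathcal G_0=1$ and $\mathcal G_0(c,c)=\frac12$, such that for $c\neq c'$*

$$
\mathcal G_0(c,c')=\frac{\delta}{2\pi i}\Big(\frac{\eta_c\eta_{c'}}{c-c'}-\frac{\bar\eta_c\bar\eta_{c'}}{\bar c-\bar c'}\Big)+O\Big(\frac{\delta^3}{|c-c'|^3}\Big).\tag{4.5}
$$

*Proof.* For $c\ne c'$ define

$$
\mathcal G_0(c,c')=-\frac{\delta}{2\pi i}\int_0^\infty\psi_\lambda(c)\psi_{-\lambda}(c')\,d\lambda
$$

along the ray $-\overline{(c-c')}\,\mathbb R_+$. The integrand does not depend on the base vertex, and it is $O(\lambda^{-2})$ at infinity.

Fix a rhombus $q$. If $q$ is not on the track of $c'$, take a shortest path from the far end of $c'$ to the far vertex of $q$. For all four sides $c$ of $q$, the poles are among the points $2/d_j$ given by its steps. The vectors $c-c'$ lie in the sector of these steps. The four rays can therefore be rotated to a common ray, and $\mathcal G_0(\cdot,c')$ is a solution at $q$.

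If $q$ is on the track of $c'$, use the steps along the track together with $\pm d_{c'}$. These lie in a closed half-plane, and the common ray is the one with $\lambda d_{c'}$ imaginary.

When $c'$ is a side of $q$, the integrand for $c=c'$ is $\eta_{c'}^2/(1-\lambda^2d_{c'}^2/4)$. The common ray then gives the value $-\frac12$ for the rhombus to the left of $c'$, and $+\frac12$ for the rhombus to the right. Setting $\mathcal G_0(c',c')=\frac12$ thus gives $(1-U)\mathcal G_0=1$.

For (4.5), use the ray corresponding to the bisector of the sector, or of the half-plane. The integral is clearly bounded when $|c-c'|=O(\delta)$. Otherwise split it at $|\lambda|=2/\delta$. By (4.4), the inner part gives the first term of (4.5), with the stated error. By (4.3), the outer part gives the second term in the same way. ∎

**Lemma 5.** *Let the origin be a white vertex and let $\nu>0$. There is a multivalued solution $X_\nu$, with the monodromy of $z^{\nu-1/2}$ around the origin, such that for large $|c|/\delta$*

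$$
X_\nu(c)=\eta_c\,c^{\nu-1/2}+\mu(\nu)\,\bar\eta_c\,\bar c^{-\nu-1/2}+O(\delta^2|c|^{\nu-5/2}).\tag{4.6}
$$

*Proof.* Take the origin as base vertex, and put

$$
X_\nu(c)=\frac{\Gamma(\nu+\frac12)}{2\pi i}\oint\lambda^{-\nu-1/2}\psi_\lambda(c)\,d\lambda .
$$

The contour runs clockwise around all poles, in the cut plane $|\arg\lambda+\arg c|<\pi$. This choice of branch gives the monodromy. For any rhombus, a shortest path to its far vertex shows that one contour and one branch serve all four sides. So $X_\nu$ is a solution at every rhombus, including those at the origin.

Deform the contour into the circles $|\lambda|=1/|c|$ and $|\lambda'|=1/|c|$, joined by the two sides of the bisector ray. Split it at $|\lambda|=2/\delta$. The inner part is a truncated Hankel contour. By (4.4) and Hankel's formula

$$
\frac1{2\pi i}\int\lambda^{-s}e^{\lambda c}\,d\lambda=\frac{c^{s-1}}{\Gamma(s)},
$$

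it gives the first term of (4.6), with the stated error. By (4.3), the outer part is a Hankel integral of

$$
-(\delta/2)^{2\nu}\,\lambda'^{\,\nu-1/2}\,\overline{\psi_{\overline{\lambda'}}(c)}\;d\lambda' .
$$

It gives the second term, with a smaller error. ∎

### D. An a priori bound

**Lemma 6.** *Consider the $r$-fold cover of a planar tiling, branched at a white vertex, with monodromy $(-1)^{r-1}$ there, $r\geq1$. A solution that is $O(|c|^{-1/2-\varepsilon})$ at infinity, for some $\varepsilon>0$, vanishes.*

*Proof.* We use the primitive of $X^2$ and its maximum principle [15,22]. Since $U$ is real, we may take $X$ real. Orthogonality of (2.4) allows us to define $H$ on the vertices by $H(w)-H(u)=X(c)^2$ for each corner $c=uw$. The decay of $X$ implies that $H$ has a limit at infinity.

Suppose that $H$ exceeds this limit somewhere. Then it attains its maximum at a white vertex $w_0$. In a rhombus at $w_0$, equation (2.4) gives

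$$
H(w_1)-H(w_0)=X_4^2-X_1^2=\frac{\sin^2\theta\,(X_1^2+X_2^2)+2\sin\theta\,X_1X_2}{\cos^2\theta}.\tag{4.7}
$$

Continue $\eta$ continuously around $w_0$. The values of $X$ are then antiperiodic, also when $w_0$ is the branch point. Two consecutive values are $\pm(X_1,-X_2)$.

Unless all these values vanish, some rhombus therefore has $X_1X_2\ge0$ and $(X_1,X_2)\neq0$. This makes (4.7) positive, which is impossible. So $X$ vanishes on all rhombi at $w_0$, and the maximum spreads to their vertices. Then $H$ is constant, a contradiction.

Exchanging the colours excludes a value below the limit. Hence $H$ is constant and $X=0$. ∎

We now allow complex characteristics. Let $\mathcal L_\chi$ be $\mathcal L_0$ twisted by the multipliers $e^{2\pi ia_l}$ along $A_l$ and $e^{-2\pi ib_l}$ along $B_l$. Let $U_\chi$ be the corresponding matrix. The conjugate of a section of $\mathcal L_\chi$ is a section of $\mathcal L_{-\bar\chi}$. Accordingly we put

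$$
\tilde\Theta_\chi=\overline{\Theta_{-\bar\chi}},\qquad \tilde S_\chi=\overline{S_{-\bar\chi}},\qquad\mathcal O=\{\chi:\Theta_\chi\tilde\Theta_\chi\ne0\}.
$$

These functions are holomorphic in $\chi$. The set $\mathcal O$ is the complement of an analytic hypersurface, so it is connected.

Near $p_j$, a holomorphic section of $\mathcal L_\chi$ has a Laurent series in the powers $z^{\nu-1/2}$, where $\nu=(m+\frac12)/n_j$ and $m\in\mathbb Z$. We have

$$
z^{\nu-1/2}(dz)^{1/2}=n_j^{1/2}\,\zeta_j^m\,(d\zeta_j)^{1/2}.\tag{4.8}
$$

A global section with only $\nu>0$ is therefore a holomorphic half-differential of characteristic $\chi$. By Riemann's theorem it vanishes if $\Theta_\chi\neq0$.

Choose Hermitian metrics on $\mathcal L_\chi$ that are continuous in $\chi$ and flat near the $p_j$. Let $\rho$ be the distance to $\{p_j\}$, and put $\|X\|_\beta=\max_c\rho(c)^\beta|X(c)|$.

**Proposition 7.** *Fix $0<\varepsilon<1/(2n)$. For small $\delta$, uniformly for $\chi$ in a compact subset of $\mathcal O$,*

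$$
\|X\|_{1/2+\varepsilon}\le C\delta^{-1}\|(1-U_\chi)X\|_{3/2+\varepsilon}.\tag{4.9}
$$

*In particular $1-U_\chi$ is invertible.*

*Proof.* We start with a local statement. Suppose that, on a planar disc, $X$ is bounded and $(1-U)X=o(\delta)$. For a smooth cutoff $\vartheta$, Lemma 6 with $r=1$ gives

$$
\vartheta X=\mathcal G_0(1-U)(\vartheta X).
$$

Here $(1-U)(\vartheta X)$ is the sum of a term $o(\delta)$ and a term $O(\delta)$ supported where $\vartheta$ varies. By (4.5) and Montel's theorem, a subsequence satisfies

$$
X=\eta f+\bar\eta\tilde f+o(1)
$$

on a smaller disc, with $f$ holomorphic and $\tilde f$ antiholomorphic. Adjacent sides of a rhombus have uniformly non-collinear $\eta$. So $f$ and $\tilde f$ are determined by $X$ and inherit its bounds.

Now suppose that (4.9) fails. There is then a sequence with $\delta\to0$, convergent $\chi$, $\|X\|_{1/2+\varepsilon}=1$ and $\|(1-U)X\|_{3/2+\varepsilon}=o(\delta)$. Let the first norm be attained at distance $\rho_*$ from the zeros. After passing to a subsequence, one of three cases occurs.

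*Case 1: $\rho_*$ stays away from zero.* We obtain a nonzero pair $(f,\tilde f)$ on $\Sigma\setminus\{p_j\}$, bounded by $C\rho^{-1/2-\varepsilon}$. This bound excludes every exponent $\nu<0$. Since the limit of $\chi$ is in $\mathcal O$, both sections vanish, a contradiction.

*Case 2: $\delta\ll\rho_*\ll1$.* Rescale lengths by $\rho_*$, and multiply $X$ by $\rho_*^{1/2+\varepsilon}$. We obtain a nonzero pair on the infinite cone, bounded by $C|z|^{-1/2-\varepsilon}$. All its Laurent coefficients vanish, because no $\nu$ equals $-\varepsilon$. This is a contradiction.

*Case 3: $\rho_*=O(\delta)$.* Rescale in the same way by $\delta$. The angle bound lets us extract a local limit of the tilings and of the spinors. The limit is a nonzero solution that contradicts Lemma 6. ∎

## V. EVALUATION OF THE DETERMINANTS

Throughout Sections V A and V B, $\chi$ lies in a compact subset of $\mathcal O$. We write $\mathcal G=(1-U_\chi)^{-1}$ and $M=\operatorname{diag}(\mu_{jm})$.

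### A. The Green function to second order

Let $\varphi(x)$ be the vector, indexed by $\mathcal I$, of coefficients of $\zeta_j(y)^m$ in $S(x,y)$. Let $\phi(y)$ be the vector of coefficients of $\zeta_j(x)^m$. The entry $\varphi_{jm}$ has the single principal part $\zeta_j^{-m-1}$, and its Taylor coefficients form a column of $\mathbf S$. A tilde denotes the same objects built from $\tilde S$.

Fix a corner $c'$ with midpoint $y$, at distance bounded below from the $p_j$. Put $\alpha=\eta_{c'}$ and $\beta=-\bar\eta_{c'}$, and define

$$
f=\alpha S(\cdot,y)+\varphi^TM\tilde{\mathbf f},\qquad \tilde f=\beta\tilde S(\cdot,y)+\tilde\varphi^TM\mathbf f,\tag{5.1}
$$

where the vectors $\mathbf f,\tilde{\mathbf f}$ solve

$$
\mathbf f=\alpha\phi(y)+\mathbf SM\tilde{\mathbf f},\qquad \tilde{\mathbf f}=\beta\tilde\phi(y)+\tilde{\mathbf S}M\mathbf f.\tag{5.2}
$$

Since $M\to0$, this system has a unique bounded solution. It says that $\mathbf f$ and $\tilde{\mathbf f}$ are the first Taylor coefficients of $f$ and $\tilde f$. By (4.8), near each $p_j$,

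$$
\begin{aligned}
f&=\sum_{\nu>0}f_\nu z^{\nu-1/2}+\sum_{0<\nu<1}\mu(\nu)\tilde f_\nu z^{-\nu-1/2},\\
\tilde f&=\sum_{\nu>0}\tilde f_\nu\bar z^{\nu-1/2}+\sum_{0<\nu<1}\mu(\nu)f_\nu\bar z^{-\nu-1/2}.
\end{aligned}\tag{5.3}
$$

This is the same pairing of powers as in (4.6).

Pull $X_\nu$ back to the neighbourhood of $p_j$. Both $X_\nu$ and $\bar X_\nu$ are solutions there. Define

$$
\begin{aligned}
Y_\nu&=X_\nu-\big[z^{\nu-1/2},\ \mathbf 1_{\nu<1}\,\mu(\nu)\bar z^{-\nu-1/2}\big],\\
Y_y&=\frac{2\pi i}{\delta}\mathcal G_0(\cdot,c')-\Big[\frac{\alpha}{z-y},\frac{\beta}{\bar z-\bar y}\Big].
\end{aligned}
$$

Sampled functions are given the value zero at the vertex $p_j$. Take smooth cutoffs $\vartheta_j,\vartheta_y$ with disjoint supports of fixed size, equal to one near $p_j$ and near $y$. Set

$$
X^{\rm app}=[f,\tilde f]+\vartheta_yY_y+\sum_j\vartheta_j\sum_{0<\nu<2}\big(f_\nu Y_\nu+\tilde f_\nu\bar Y_\nu\big).
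$$

We estimate the residual $R=(1-U)X^{\rm app}-\frac{2\pi i}\delta\mathbf 1_{c'}$ in four regions.

* Outside the supports of the cutoffs, $R=O(\delta^3)$ by (4.2).
* Where $\vartheta_y=1$, the spinor $X^{\rm app}$ is $\frac{2\pi i}\delta\mathcal G_0$ plus the sample of a regular pair. Again $R=O(\delta^3)$.
* Where a cutoff varies, Lemmas 4 and 5 give $Y=O(\delta^2)$; note that $\mu(\nu)=O(\delta^2)$ for $\nu>1$. Also $(1-U)Y=O(\delta^3)$ by (4.2). Commuting $U$ with the cutoff costs $O(\delta|Y|)$, so $R=O(\delta^3)$.
* Where $\vartheta_j=1$, equation (5.3) shows that $X^{\rm app}$ is an exact solution plus the sample of the terms with $\nu>2$. These terms are $O(\rho^{3/2})$, with third derivatives $O(\rho^{-3/2})$. Thus $R=O(\delta^3\rho^{-3/2})$. On rhombi touching $p_j$ the same bound follows directly from the size of the terms.

Hence $\|R\|_{3/2+\varepsilon}=O(\delta^3)$, and Proposition 7 gives

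$$
\Big\|\frac{2\pi i}{\delta}\mathcal G(\cdot,c')-X^{\rm app}\Big\|_{1/2+\varepsilon}=O(\delta^2).\tag{5.4}
$$

In the coordinate $z$, write the finite parts of $f$ and $\tilde f$ at $y$ as $\alpha r_{11}+\beta r_{12}$ and $\alpha r_{21}+\beta r_{22}$. The $r_{ab}$ are smooth functions of $y$, with derivatives bounded uniformly in $\delta$. Evaluating (5.4) at $c'$ gives

$$
\frac{2\pi i}\delta\Big(\mathcal G(c',c')-\frac12\Big)=\eta_{c'}^2\,r_{11}-\bar\eta_{c'}^2\,r_{22}+r_{21}-r_{12}+O(\delta^2).\tag{5.5}
$$

From (3.1), (5.1) and (5.2),

$$
r_{11}=r+\varphi^TQ\phi,\qquad Q=M\tilde{\mathbf S}M(1-\mathbf SM\tilde{\mathbf S}M)^{-1},\qquad r\,dz=\sum_l\frac{\partial_l\Theta[\chi](0)}{\Theta_\chi}v_l.\tag{5.6}
$$

Likewise $r_{22}=\tilde r+\tilde\varphi^T\tilde Q\tilde\phi$, with tilded and untilded objects exchanged.

### B. The logarithmic derivative

Let $\partial$ be $\partial/\partial b_l$ or $\partial/\partial a_l$. Let $\gamma$ be a closed lattice path of $O(1/\delta)$ steps that follows $A_l$ or $B_l$, respectively. Increasing this coordinate by $\tau$ imposes an additional jump $f_{\rm right}=e^{-2\pi i\tau}f_{\rm left}$ across $\gamma$.

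On the lattice, the jump multiplies row $c$ of $U$ by $e^{-2\pi i\tau s_c}$ for each step $c$ of $\gamma$. In particular $\det(1-U_\chi)$ is entire in $\chi$. Using $U\mathcal G=\mathcal G-1$ and $\sum s_c=0$, we obtain

$$
\partial\log\det(1-U_\chi)=2\pi i\sum_{c\in\gamma}s_c\Big(\mathcal G(c,c)-\frac12\Big).
$$

Insert (5.5). Since $\delta\eta_c^2=d_c$, the first two terms are midpoint sums for contour integrals, with error $O(\delta^2)$. In the mixed terms, replace $r_{ab}(c)$ by $\langle r_{ab}\rangle_c$. This costs $O(\delta^2)$ in total, and the resulting sum vanishes by (4.1). Therefore

$$
\partial\log\det(1-U_\chi)=\oint_\gamma\big(r_{11}\,dz-r_{22}\,d\bar z\big)+O(\delta^2).\tag{5.7}
$$

We now identify the integral. Differentiating the theta series gives

$$
\partial_{b_l}\log\Theta_\chi=\oint_{A_l}r\,dz,\qquad\partial_{a_l}\log\Theta_\chi=\oint_{B_l}r\,dz+2\pi ib_l .
$$

For $\tilde\Theta_\chi$ the right-hand sides are $-\oint_{A_l}\tilde r\,d\bar z$ and $-\oint_{B_l}\tilde r\,d\bar z-2\pi ib_l$. In both cases,

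$$
\partial\log(\Theta_\chi\tilde\Theta_\chi)=\oint_\gamma(r\,dz-\tilde r\,d\bar z).\tag{5.8}
$$

Next, $\partial S(x,y)$ has no pole at $x=y$. Its jump in $x$ across $\gamma$, right minus left, is $-2\pi iS(x,y)$. By Plemelj's formula and the absence of holomorphic sections,

$$
\partial S(x,y)=-\oint_\gamma S(x,\xi)S(\xi,y)\,d\xi .
$$

Taking Taylor coefficients, and repeating the argument for $\tilde S$, gives

$$
\partial\mathbf S=-\oint_\gamma\phi\,\varphi^T\,dz,\qquad\partial\tilde{\mathbf S}=\oint_\gamma\tilde\phi\,\tilde\varphi^T\,d\bar z .
$$

A change of trivialization at the $p_j$ conjugates $\mathbf S$ and $\tilde{\mathbf S}$ by the same diagonal matrix. It does not affect the following determinant, whose derivative is

$$
\begin{aligned}
\partial\log\det(1-\mathbf SM\tilde{\mathbf S}M)&=-\operatorname{Tr}(Q\,\partial\mathbf S)-\operatorname{Tr}(\tilde Q\,\partial\tilde{\mathbf S})\\
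&=\oint_\gamma\big(\varphi^TQ\phi\,dz-\tilde\varphi^T\tilde Q\tilde\phi\,d\bar z\big).
\end{aligned}\tag{5.9}
$$

Define

$$
\Phi_\delta(\chi)=\Theta_\chi\tilde\Theta_\chi\det(1-\mathbf SM\tilde{\mathbf S}M).
$$

Equations (5.6)–(5.9) combine to give, locally uniformly on $\mathcal O$,

$$
\partial\log\det(1-U_\chi)=\partial\log\Phi_\delta(\chi)+O(\delta^2).\tag{5.10}
$$

### C. Proof of Theorem 2

Choose a spin structure $l$ with $\Theta_l\ne0$. Integrate (5.10) along paths from $l$ in the connected set $\mathcal O$. This gives, locally uniformly on $\mathcal O$,

$$
\frac{\det(1-U_\chi)}{\det(1-U_l)}-\frac{\Phi_\delta(\chi)}{\Phi_\delta(l)}=O(\delta^2).\tag{5.11}
$$

By the Cauchy–Binet formula,

$$
\Phi_\delta(\chi)=\sum_{|I|=|J|}(-1)^{|I|}\mu_I\mu_J\,D_{IJ}(\chi)\,\overline{D_{JI}(-\bar\chi)}.
$$

So the left side of (5.11) is an entire function of $\chi$. Every point of $\mathbb C^{2g}$ is the centre of a complex disc whose boundary lies in $\mathcal O$. The maximum principle therefore extends (5.11) to every $\chi$, including those with $\Theta_\chi=0$.

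For real $\chi$ we have $\Theta_{-\chi}=\Theta_\chi$ and $S_{-\chi}(x,y)=-S_\chi(y,x)$. Hence $D_{JI}(-\chi)=(-1)^{|I|}D_{IJ}(\chi)$, and $\Phi_\delta(k)$ is the sum in (3.4). Lemma 1 now proves the theorem, with $N_\delta=P_l\,\Phi_\delta(l)^{-1/2}$. ∎

### D. Proof of Corollary 3

Every term of (3.4) is $O(\delta^{4/n})$, except the empty term and those with $I=\{(i,0)\}$, $J=\{(j,0)\}$. Thus

$$
(P_k/N_\delta)^2=|\Theta_k|^2+\sum_{i,j}\kappa_i\kappa_j\,|D_{(i,0)(j,0)}(k)|^2+O(\delta^{4/n}).
$$

For odd $k$ we have $D_{(i,0)(j,0)}=h_k(p_i)h_k(p_j)$, so the double sum is $(\sum_j\kappa_j|h_k(p_j)|^2)^2$. Taking square roots proves (ii). For even $k$ with $\Theta_k=0$, the double sum vanishes.

For the other even $k$, the matrix $\mathbf S$ is antisymmetric and $\tilde{\mathbf S}=\bar{\mathbf S}$. Antisymmetric matrices satisfy [23]

$$
\det(1-AB)=\Big(\sum_{|J|\text{ even}}\mathrm{Pf}A_{JJ}\,\mathrm{Pf}B_{JJ}\Big)^2 .
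$$

Taking $A=\mathbf S$ and $B=M\bar{\mathbf S}M$ proves (i). The expansion in (iii) follows from (i) and (ii).

It remains to show that the second term in (iii) does not vanish. The functions $\Theta[k](2\mathbf z)$ embed the Jacobian in projective space [24]. The even ones have zero gradient at the origin, so the gradients of the odd ones span $\mathbb C^g$. The $h_k^2$ therefore span the holomorphic differentials, and these have no common zero. Hence $\sum_{k\text{ odd}}|h_k(p_j)|^2>0$ for every $j$. ∎

## VI. GENUS TWO LATTICES

Let $g=2$ and $n_1=n_2=2$, as in [1,2]. The two zeros of $\omega$ are exchanged by the hyperelliptic involution. We can therefore write

$$
\Sigma:\ y^2=\prod_{i=1}^6(x-x_i),\qquad\omega=\frac{dx}{y},
$$

with $p_1,p_2$ the two points at infinity. At these points $|d(1/x)/d\zeta_j|=\sqrt2$.

Even spin structures correspond to partitions of the roots into triples $T,T^c$. Odd ones correspond to single roots $x_m$. Let $\Delta(T)$ be the product of the distances between the roots in $T$. Let $\Delta_m$ be the same product for the five roots other than $x_m$. The two Thomae formulas [25] give, with a common constant $C_\Sigma$,

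$$
|\Theta_T|=C_\Sigma\big(\Delta(T)\Delta(T^c)\big)^{1/4},\qquad |h_m^2|=\frac{C_\Sigma}2\,\Delta_m^{1/4}\,\Big|\frac{(x-x_m)\,dx}{y}\Big| .
$$

The Szegő kernel is [18]

$$
S_T=\frac12\left[\Big(\frac{\Psi(x)}{\Psi(x')}\Big)^{1/4}+\Big(\frac{\Psi(x')}{\Psi(x)}\Big)^{1/4}\right]\frac{\sqrt{dx\,dx'}}{x-x'},\qquad\Psi(x)=\frac{\prod_T(x-x_i)}{\prod_{T^c}(x-x_i)}.
$$

At conjugate points its modulus is $\frac14|d\log\Psi|$. Put $\sigma_T=\sum_Tx_i-\sum_{T^c}x_i$. In the coordinates $\zeta_j$ we find

$$
|S_T(p_1,p_2)|^2=\frac{|\sigma_T|^2}8,\qquad |h_m(p_j)|^2=\frac{C_\Sigma\,\Delta_m^{1/4}}{\sqrt2}\neq0 .
$$

Corollary 3 and (2.2) now give (1.2) and (1.3). Absorbing $C_\Sigma$ into $N_\delta$, they take the algebraic form

$$
P_T=N_\delta\big(\Delta(T)\Delta(T^c)\big)^{1/4}\left(1+\frac{\Gamma(3/4)^2}{\Gamma(1/4)^2}\,\frac{|\sigma_T|^2}{16}\,\delta+O(\delta^2)\right),\tag{6.1}
$$

$$
P_m=N_\delta\left(\frac{\Gamma(3/4)}{\Gamma(1/4)}\,\Delta_m^{1/4}\,\delta^{1/2}+O(\delta^{3/2})\right).\tag{6.2}
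$$

The six vanishing ratios of determinants observed in [1] thus decay exactly as $1/L$.

The order $\delta$ in (6.1) cannot cancel from all the even ratios. Suppose that the ten numbers $|\sigma_T|$ were equal. Consider the four triples containing $x_5$, one of $x_1,x_2$, and one of $x_3,x_4$. Their $\sigma_T$ would form a parallelogram inscribed in a circle, so $x_1-x_2$ would be perpendicular to $x_3-x_4$. By symmetry, $x_1-x_2$, $x_3-x_4$ and $x_5-x_6$ would be three nonzero, mutually perpendicular vectors in the plane. This is impossible, so the rate $1/L$ is sharp on every such surface.

## VII. CONCLUSIONS

We have determined the critical Ising Pfaffians on higher genus lattices, up to a common factor, with an error $O(\delta^2)$ in their squares. Their limit depends only on the Riemann surface. Their corrections depend also on the differential $\omega$ and on the rhombus side $\delta$, but on no other feature of the lattice.

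The leading correction to the partition function comes from the odd spin structures, which do not contribute to the limit. Its order $\delta^{1/n}$ is the one expected from an energy operator at the tip of the widest cone [9], and (3.3) supplies its exact amplitude. On the genus two lattices, the even ratios have corrections of order $\mathcal N^{-1/2}$ in the number of sites $\mathcal N$. Extrapolations in integer powers of $1/\mathcal N$ miss this term.

We have not evaluated the common factor $N_\delta$, nor the terms of order $\delta^2$. At that order the errors in (4.2) enter, and we expect the details of the tiling to matter.

## References

1. R. Costa-Santos and B. M. McCoy, *Finite size corrections for the Ising model on higher genus triangular lattices*, J. Stat. Phys. **112** (2003) 889, cond-mat/0210059.
2. R. Costa-Santos and B. M. McCoy, Nucl. Phys. B **623** (2002) 439.
3. L. Alvarez-Gaumé, G. Moore and C. Vafa, Commun. Math. Phys. **106** (1986) 1.
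4. A. E. Ferdinand and M. E. Fisher, Phys. Rev. **185** (1969) 832.
5. C. Nash and D. O'Connor, Phys. Rev. Lett. **76** (1996) 1196.
6. J. Dubédat, *Dimers and families of Cauchy–Riemann operators I*, J. Amer. Math. Soc. **28** (2015) 1063.
7. M. Basok, *Dimers on Riemann surfaces and compactified free field*, arXiv:2309.14522.
8. D. Cimasoni, *The critical Ising model via Kac–Ward matrices*, Commun. Math. Phys. **316** (2012) 99.
9. J. Cardy and P. Calabrese, *Unusual corrections to scaling in entanglement entropy*, J. Stat. Mech. (2010) P04023.
10. P. Calabrese and F. H. L. Essler, J. Stat. Mech. (2010) P08029.
11. D. Cimasoni, *A generalized Kac–Ward formula*, J. Stat. Mech. (2010) P07023.
12. M. F. Atiyah, Ann. Sci. École Norm. Sup. **4** (1971) 47; D. Johnson, J. London Math. Soc. **22** (1980) 365.
13. D. Chelkak, D. Cimasoni and A. Kassel, Ann. Inst. Henri Poincaré D **4** (2017) 309.
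14. C. Mercat, Commun. Math. Phys. **218** (2001) 177.
15. D. Chelkak and S. Smirnov, Invent. Math. **189** (2012) 515.
16. M. Lis, Commun. Math. Phys. **331** (2014) 1071.
17. D. Cimasoni, Ann. Inst. Henri Poincaré D **2** (2015) 113.
18. J. D. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352 (Springer, 1973).
19. R. Kenyon and J.-M. Schlenker, Trans. Amer. Math. Soc. **357** (2005) 3443.
20. F. David and J. Scott, *Perturbing isoradial triangulations*, arXiv:2111.13560.
21. R. Kenyon, Invent. Math. **150** (2002) 409.
22. D. Chelkak, *Ising model and s-embeddings of planar graphs*, arXiv:2006.14559.
23. J. R. Stembridge, Adv. Math. **83** (1990) 96.
24. D. Mumford, *Tata Lectures on Theta I* (Birkhäuser, 1983), Chapter II.
25. J. Thomae, J. Reine Angew. Math. **71** (1870) 201; V. M. Buchstaber, V. Z. Enolski and D. V. Leykin, arXiv:1208.0990, Theorems 2.6 and 2.7.
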